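\documentclass{amsart}
\usepackage{amssymb,amsmath}

\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\cG{{\mathcal G}}
\def\cM{{\mathcal M}}
\def\cN{{\mathcal N}}
\def\cP{{\mathcal P}}
\def\cU{{\mathcal U}}
\def\cW{{\mathcal W}}
\def\fg{{\mathfrak g}}
\def\vp{\varphi}
\def\ve{\varepsilon}
\def\Sym{\operatorname{Sym}}
\def\Cas{\operatorname{Cas}}
\def\Gr{\operatorname{Gr}}
\def\Res{\operatorname{Res}}
\def\End{\operatorname{End}}
\def\rk{\operatorname{rk}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{sit}[thm]{Situation}
\theoremstyle{remark}
\newtheorem{notn}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[The strong maximal rank conjecture]{The strong maximal rank conjecture
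for quadrics in the surjective range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Aprodu--Farkas strong maximal rank conjecture for quadrics for
all but finitely many $(g,r,d)$ with $d\geq g+r/2$. This range contains every
case in which the multiplication map is expected to be surjective, and every
case in which the degeneracy locus has nonnegative expected dimension. We
specialize to rational nodal curves on which maximal rank fails, and show that
the failure disappears to first order. The main tools are discrete Wronskians,
Schubert calculus and total positivity.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The Brill--Noether theorem says which linear series exist on a general curve,
and Larson's maximal rank theorem \cite{lar} gives the Hilbert function of a
general one. The birational geometry of $\cM_g$ asks for more, namely control
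of \emph{every} linear series on a general curve. For instance, Liu, Osserman,
Teixidor i Bigas and Zhang \cite{lotz} and Farkas, Jensen and Payne \cite{fjp}
showed that for $g=22,23$, no $\fg^6_{g+3}$ on a general curve lies on a
quadric. This is a key input to the proof in \cite{fjp} that $\cM_{22}$ and
$\cM_{23}$ are of general type. The general question concerns the following
loci. We work over $\CC$.

\begin{defn}
Set $s=g-d+r$ and $\rho=g-(r+1)s$, and assume $s\geq0$ and $0\leq\rho<r-2$.
On a general curve $X$ of genus $g$, every $L\in W^r_d(X)$ then has
$h^0(L)=r+1$. Let $\Sigma^r_d(X)\subseteq W^r_d(X)$ be the locus where
$$\mu_L:\Sym^2H^0(X,L)\to H^0(X,L^{\otimes2})$$
is neither injective nor surjective. The index of $\mu_L$ is
$$\chi:=\binom{r+2}{2}-(2d+1-g)=(r-1)\left(\frac r2-s\right)-\rho.$$
\end{defn}

The quadratic case of the strong maximal rank conjecture (Conjecture 5.4 of
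\cite{af}) predicts that this determinantal locus has the expected dimension.

\begin{conj}[Aprodu--Farkas]\label{conj:smrc}
For $X$ general, every component of $\Sigma^r_d(X)$ has dimension
$\rho-1-|\chi|$. In particular, $\Sigma^r_d(X)$ is empty if this number is
negative.
\end{conj}

\begin{thm}\label{thm:main}
There is a constant $r_0$ such that Conjecture \ref{conj:smrc} holds whenever
$r\geq r_0$ and $d\geq g+r/2$.
\end{thm}

The inequality $d\geq g+r/2$ says that $s\leq r/2$, so only finitely many
triples in this range have $r<r_0$. The range contains the whole surjective
range $\chi\geq0$, and all cases with $\rho-1-|\chi|\geq-1$. Its boundary
$d=g+r/2$ is the family to which the cases of \cite{lotz} belong.

\begin{cor}\label{cor:normal}
If $r\geq r_0$, $\rho<r-2$ and $\chi\geq\rho$, then every $\fg^r_d$ on a
general curve of genus $g$ is projectively normal. The last inequality is
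automatic when $d\geq g+r/2+2$.
\end{cor}

For $\rho=0$ the conjecture follows from \cite{lar}, and for $s\leq1$ from the
theorem of Green and Lazarsfeld \cite{gl}. Teixidor i Bigas \cite{te1} proved
injectivity for $d\leq g+1$, and Bakker and Farkas \cite{bf} treated cases
arising from Mercat's conjecture. Cotterill, Gonzalo and Zhang \cite{cgz}
showed that $\Sigma^r_d(X)$ is nonempty in many cases of the surjective range.
Recently Robu \cite{ro} and Lian \cite{li} have constructed components of the
expected dimension of such degeneracy loci; see also the survey \cite{vog}.
Theorem \ref{thm:main} is an upper bound for \emph{all} components.

The proofs in \cite{lotz,fjp} degenerate to a curve on which maximal rank can
be checked. We instead use curves on which it fails badly: the rational nodal
curves obtained by gluing $p_i$ to $qp_i$, for a fixed $q$. These behave like
curves on a K3 surface, where failures of maximal rank were found by Voisin
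\cite{voi} and by Farkas and Popa \cite{fp}. Their advantage is that all
linear series on them, with the kernels and cokernels of their multiplication
maps, have a uniform description. Moving the nodes gives a pairing between the
kernel and the dual of the cokernel, and an excess component of
$\Sigma^r_d$ forces this pairing to be very degenerate along a subvariety of
codimension $O(r)$ in a Grassmannian of dimension $g-\rho$. We then push the
subvariety through a long chain of Schubert varieties. Each step yields an
orthogonality relation for a polynomial against a positive measure, and
eventually there are too many.

Several ingredients are adapted from earlier work. The systems of
\S\ref{sec:systems} imitate the vector bundles of Lazarsfeld \cite{laz} and
Mukai, and Propositions \ref{prop:petri} and \ref{prop:structure} are modeled
on the simplicity arguments of \cite{laz} and of Pareschi \cite{pa}, although
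we use no surface. The passage from cokernels to rank-$2$ bundles is from
\cite{gl}. Our use of Pl\"ucker formulas and osculating Schubert varieties
follows Eisenbud and Harris \cite{eh}, with the discrete Wronskians familiar
from the Bethe ansatz \cite{mv} in place of ordinary ones.

The paper is organized as follows. In \S\ref{sec:systems} we study spaces of
rational functions under the shift $x\mapsto qx$, and in \S\ref{sec:nodal} we
apply this to linear series on our nodal curves. In \S\ref{sec:coker} we
classify the elements of the cokernel. In \S\ref{sec:nondegen} we compute the
leading terms of the pairing, and in \S\ref{sec:crit} we bound its kernel.
The proof of Theorem \ref{thm:main} is completed in \S\ref{sec:proof}.

\begin{rem}
We have not computed $r_0$. We do not treat the rest of the injective range,
$d<g+r/2$, and we do not address the nonemptiness of $\Sigma^r_d(X)$. For
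$s\leq r/4$, the theorem follows quickly from a theorem of Teixidor i Bigas
\cite{te2} on rank-$2$ bundles. The substance is the case $r/4<s\leq r/2$,
whose proof does not use that theorem.
\end{rem}

\section{Systems of rational functions}\label{sec:systems}

In this section we develop the linear algebra which takes the place of vector
bundles on a K3 surface. Until \S\ref{sec:proof}, we consider a sequence of
triples $(g,r,d)$ with $r\to\infty$, $r/4<s\leq r/2$ and $0\leq\rho<r-2$. The
symbols $O(\cdot)$ and $o(\cdot)$ refer to this sequence, and we freely pass
to subsequences.

\begin{notn}
Fix a real number $q>1$. Let $k\supseteq\CC$ be algebraically closed, and let
$K=k(x)$. Put $(\sigma h)(x)=h(qx)$, $\Delta=\sigma-1$ and $\theta=x\,d/dx$.
The \textbf{Casoratian} of $h_1,\dots,h_n$ is
$\Cas(h_1,\dots,h_n)=\det(\sigma^{i-1}h_j)$.
\end{notn}

If the $h_j$ are Laurent series with leading terms $x^{o_j}$, the $o_j$ being
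distinct, then the leading term of the Casoratian is $x^{\sum o_j}$ times the
Vandermonde determinant of the $q^{o_j}$. So the Casoratian of $k$-independent
series is nonzero.

\begin{defn}
A \textbf{system} is a finite-dimensional $k$-subspace $U$ of a $K$-vector
space. Its \textbf{rank} is $t=\dim_KKU$, and its \textbf{nullity} is
$u=\dim U-t$. Put $F=(KU)^*\subseteq U^*\otimes K$. We set
$\delta(U)=\dim(F+\sigma F)/F$, and let $\deg U$ be the degree of the map
$\PP^1\to\Gr(t,U^*)$ given by $F$. Elements of $U^*\otimes K$ are
\textbf{covectors}, and those of $U^*$ are \textbf{constant}.

The system is \textbf{cyclic} if $t,u>0$ and
$F=\langle v,\sigma v,\dots,\sigma^{t-1}v\rangle$ for an injective map
$v:U\to K$. In this case, $I(U)\subseteq\Sym^2U$ denotes the space of
quadratic forms on $U^*$ which vanish identically on $F+\sigma F$.
\end{defn}

In a cyclic system, the generator $v$ spans
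$F\cap\sigma^{-1}F\cap\dots\cap\sigma^{1-t}F$, so it is unique up to $K^*$.
By the Casoratian criterion,
\begin{equation}\label{eq:simple}
\text{a subspace of a cyclic system which has rank less than $t$ has nullity
$0$.}
\end{equation}

\begin{lem}\label{lem:cyclic}
Let $U\neq0$ be a system.
\begin{enumerate}
\item If $F$ contains no nonzero constant covector, then $\delta(U)\geq1$, and
if equality holds then $U$ is cyclic.
\item If $U'=U\cap KU'$ and $U''=U/U'\subseteq KU/KU'$, then
$\delta(U)\geq\delta(U')+\delta(U'')$ and $\deg U\geq\deg U'+\deg U''$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) A $\sigma$-stable subspace is spanned by constant covectors, by uniqueness
of reduced echelon form. Hence $\delta\geq1$. If $\delta=1$, put $F^0=F$ and
$F^{j+1}=F^j\cap\sigma^{-1}F^j$. By induction, $F^{j+1}$ and $\sigma F^{j+1}$
are hyperplanes in $F^j$, distinct unless they are zero. Thus $F^{t-1}=Kv$
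for some $v\neq0$. The covectors $v,\dots,\sigma^{t-1}v$ lie in $F$, and they
are independent, since otherwise they would span a $\sigma$-stable subspace.
An element of $U$ killed by $v$ is killed by $F$, so it is zero.

(2) The restriction $F\to F'$ is surjective with kernel $F''$. Moreover
$F+\sigma F$ contains $F''+\sigma F''$ and maps onto $F'+\sigma F'$. This gives
the first inequality. For the second, take degrees of the corresponding
subbundles of trivial bundles on $\PP^1$.
\end{proof}

\begin{lem}\label{lem:plucker}
Let $U$ be cyclic of dimension $N=t+u$, and let $o_1<\dots<o_N$ be the orders
at $0$ of $v(U)$. Then
\begin{equation}\label{eq:plucker}
0\leq\sum_j(o_{j+1}-o_j-1)\min(j,t,u,N-j)\leq\deg U-tu.
\end{equation}
If moreover $t=s+O(1)$, $u=r+O(1)$ and $\deg U=tu+O(r)$, then:
\begin{enumerate}
\item $\dim I(U)\geq(u-t)^2/2-O(r)$;
\item for a suitable generator $v$, the space $v(U)\subseteq K$ is defined
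over a field of transcendence degree $O(r)$ over $\CC$.
\end{enumerate}
\end{lem}

\begin{proof}
The Pl\"ucker coordinates of $F$ are the Casoratians of $t$ elements of
$v(U)$. The orders of two of them differ by at most $\deg U$. Comparing the
$t$ lowest orders with the $t$ highest gives \eqref{eq:plucker}.

Let $F_j$ be the subbundle generically spanned by $v,\dots,\sigma^{j-1}v$, and
let $-e_j$ be its degree. For $0<j<N$, the natural map of line bundles
\begin{equation}\label{eq:ram}
F_j/\sigma F_{j-1}\to F_{j+1}/\sigma F_j
\end{equation}
is nonzero, and it vanishes at the fixed points $0,\infty$ of $\sigma$. Hence
$e_j-j(N-j)$ is concave in $j$. It is zero for $j=0,N$ and $O(r)$ for $j=t$,
so it is $O(r)$ for all $j$, and $e_{j+1}\geq e_j$ for $j\leq t$.

If a constant quadratic form vanishes on $F_j$, it also vanishes on
$\sigma F_j$. Its restriction to $F_{j+1}$ is then divisible by the equations
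of these two hyperplanes, and the quotient is a section of a line bundle of
degree $2(e_{j+1}-e_j)$. Summing over $0\leq j\leq t$, we find that $I(U)$ has
codimension at most $2e_{t+1}+t+1=2tu+O(r)$, which is (1).

For (2), take $v(U)$ to consist of polynomials with no common zero. Let $G_j$
be the greatest common divisor of the Casoratians of $j$ of them, so that
$G_0=G_1=1$. On the affine line, the divisor of \eqref{eq:ram} is that of
$G_{j+1}\sigma G_{j-1}/(G_j\sigma G_j)$. These divisors have total degree at
most $e_1+e_{N-1}=O(r)$, and they determine $G_N$. Finally, $G_N$ determines
$v(U)$ up to finitely many choices, because the Casoratian is a
base-point-free linear projection of a Grassmannian, hence a finite map.
\end{proof}

\section{Linear series on rational nodal curves}\label{sec:nodal}

Let $\mathcal B$ be the space of $2g$ distinct points $p_i,p_i'\in\CC^*$, and
put $\cP=\mathcal B\times(\PP^1)^g$. A point $(p,p',z)$ of $\cP$ gives a curve
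$X_0$, obtained from $\PP^1$ by gluing $p_i$ to $p_i'$, and a line bundle $L$.
Its sections are the polynomials $y$ of degree at most $d$ with
$y(p_i')=z_iy(p_i)$. If $z_i$ is $0$ or $\infty$, the node is replaced by a
line on which $L$ has degree $1$; the other nodes are called \textbf{free}.
This is the usual flat family of quasistable curves and line bundles, obtained
by blowing up $\{x=p_i',z_i=0\}$ and $\{x=p_i,z_i=\infty\}$ before gluing.
Pushing $L$ forward to a torsion-free sheaf $\bar L$ on the stable model maps
$(\PP^1)^g$ onto the compactified Jacobian; see \cite{ca}. Since $d\geq g$,
we always have $H^1(L^{\otimes2})=0$.

\begin{sit}\label{sit:nodal}
Suppose $(X_0,L)$ is a $k$-point of $\cP$ with $h^0(L)\geq r+1$, such that
$p_i'=qp_i$ for all $i$ and the $p_i$ are algebraically independent over
$\CC$. Put $V=H^0(L)$ and $V'=H^0(\omega\otimes L^{-1})$.
\end{sit}

Let $\cW\subseteq K$ be the space of functions on $\PP^1$ with at worst simple
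poles at the $p_i'$ and no other poles. Then $H^0(\omega)=\Delta\cW\cdot dx/x$.
We omit the factor $dx/x$, also when taking residues. By restriction to the
main component we view $V$ and $V'$ as subspaces of $K$, with
$VV'\subseteq\Delta\cW$. These products have no poles at a node which is not
free. For $V_1\subseteq K$, write
$V_1^\perp=\{m\in K:mV_1\subseteq\Delta\cW\}$.

\begin{lem}\label{lem:bn}
Let $V_1,V_1'\subseteq K$ be nonzero and finite-dimensional, with
$V_1V_1'\subseteq\Delta\cW$. Let $m$ be a column vector whose entries are a
basis of $V_1'$. Then
$$U(V_1,V_1'):=\{\psi\in\cW^{\dim V_1'}:\Delta\psi\in V_1\cdot m\}$$
is cyclic, of rank $\dim V_1'$, nullity $\dim V_1$ and degree at most $g$. In
particular, $\dim V_1\cdot\dim V_1'\leq g$.
\end{lem}

\begin{proof}
This space is an extension of $V_1$ by the space $U_0$ of constant vectors.
The coordinates $\vp_a$ are a basis of $F$, and $\Delta\vp_a=m_af$, where the
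covector $f$ is the projection to $V_1$. So $\delta=1$. If $\sum c_a\vp_a$ is
constant, then evaluating on $U_0$ shows that the $c_a$ are constant, and
applying $\Delta$ shows that they vanish. Thus Lemma \ref{lem:cyclic} applies.
The residue of $m\otimes f$ at $p_i'$ has rank at most $1$, so the Pl\"ucker
coordinates lie in $\cW$. This bounds the degree, and \eqref{eq:plucker} gives
the last assertion.
\end{proof}

Since $(r+1)(s+1)>g$, we conclude in Situation \ref{sit:nodal} that
$\dim V=r+1$, $\dim V'=s$ and $V^\perp=V'$. For the same reason $V$ generates
$L$ and $\bar L$, as a base point would enlarge $V^\perp$ by Riemann--Roch. We
also have $\dim V'^\perp/V\leq\rho/s=O(1)$.

From now on $U=U(V,V')$, with $U_0$, $F$, $\vp_a$, $m$ and $f$ as above. As
$\deg U\geq g-\rho$, the $\vp_a$ have poles at all but at most $\rho$ of the
$p_i'$. So at most $\rho$ nodes fail to be free. Moreover, the pair $(U,U_0)$
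determines all but at most $\rho$ of the $p_i'$: they are the zeroes of the
Pl\"ucker coordinate of $F$ corresponding to $U_0$.

\begin{lem}\label{lem:quadrics}
The projection $U\to V$ maps $I(U)$ isomorphically onto the space of
$Q\in\Sym^2V$ with $Q(f,f)=0$ in $K$. This space contains $\ker\mu_L$ with
codimension at most $\rho$.
\end{lem}

\begin{proof}
Let $\kappa\in\Sym^2U$ lift such a $Q$, and put
$y_a=\kappa(\vp_a,f)=\kappa(\sigma\vp_a,f)$. The two expressions have no
common finite pole, so $y_a$ is a polynomial of degree at most $d$. Expand
$$\vp_a(p_i'e^\zeta)=(\sigma\vp_a)(p_ie^\zeta)=R/\zeta+R_0+O(\zeta).$$
At both $p_i$ and $p_i'$ we have $y_a=\kappa(R_0,f)+\kappa(R,\theta f)$. The
last term vanishes, because $R$ is a multiple of the value of $f$ and
$\kappa(f,\theta f)=0$. Hence $y_a$ satisfies the gluing conditions, and
$y_a\in V$. We can therefore modify $\kappa$ by an element of $U_0\cdot U$ to
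make all $y_a$ vanish, uniquely up to $\Sym^2U_0$. Then the
$\kappa(\vp_a,\vp_b)$ are $\sigma$-invariant, hence constant, and a unique
further modification kills them. Finally, each inserted line imposes at most
one more condition on $Q$.
\end{proof}

The next result is a Petri theorem together with a form of very ampleness.
The second part uses the full strength of the hypothesis $\rho<r-2$.

\begin{prop}\label{prop:petri}
In Situation \ref{sit:nodal}:
\begin{enumerate}
\item the map $V\otimes V'\to\Delta\cW$ is injective;
\item every hyperplane $V_1\subset V$ has $V_1^\perp=V'$.
\end{enumerate}
\end{prop}

\begin{proof}
We treat both parts together, setting $V_1=V$ for (1). Let $m'$ be a basis of
$V_1^\perp$ extending $m$. Call a point of the stable model \emph{special} if
$V_1$ does not generate $\bar L$ there.

If (1) fails, there is a nontrivial relation $\sum_aA_am_a'=0$ with
$A_a\in V$. Suppose (2) fails. Since $r(s+2)>g$, we have $\dim V_1^\perp=s+1$,
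so by Riemann--Roch there are at most two special points. The relations
$\sum_aA_am_a'=0$ with $A_a\in V$ and $A_{s+1}\in V_1$ form a space of
dimension at least $r-\rho\geq3$. We choose a nontrivial one for which the
section $A_{s+1}m'_{s+1}$ of $\omega$ vanishes at the special points.

We claim that for $\psi\in U(V_1,V_1^\perp)$, the function
$y_\psi=\sum A_a\psi_a=\sum A_a\sigma\psi_a$ lies in $V'^\perp$. For
$n\in V'$, the product $ny_\psi$ vanishes at $0$ and $\infty$, and has at
worst simple poles at the $p_i,p_i'$. Its residues at $p_i$ and $p_i'$ add up
to
\begin{equation}\label{eq:defect}
\sum_a\Res_{p_i'}(\psi_a)\cdot\bigl(nA_a+\sigma(nA_a)\bigr)(p_i),
\end{equation}
and we must show that this is zero.

At a node which is neither free nor special, $\psi$ has no pole. At a special
node, the products $V_1V'$ have no poles, so only $a=s+1$ can contribute. If
it does, then $ym'_{s+1}$ has a pole for some $y\in V_1$, and so
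$nA_{s+1}=(ny)(A_{s+1}m'_{s+1})/(ym'_{s+1})$ vanishes on both branches. At any
other node, divide $V$ and multiply $m'$ by an element of $V_1$ generating $L$
there. The elements of $V$ then have equal values at $p_i$ and $p_i'$, the
$m_a'$ have opposite residues, and \eqref{eq:defect} is a multiple of
$$\Gamma_i=\sum_a\Res_{p_i}(m_a')\bigl(\theta A_a(p_i)-\theta A_a(p_i')\bigr).$$

To see that $\Gamma_i=0$, take a derivation $\partial$ of $k$ over $\CC$ with
$\partial p_i=p_i$ and $\partial p_j=0$ for $j\neq i$, and let it act on $K$
with $\partial x=0$. The function $\varrho=\sum\partial(A_a)m_a'$ is unchanged
by rescalings such as the one just made. Note that $\partial$ lowers the order
of a function at a point by at most $1$, and does not lower it at a point
which $\partial$ fixes. It follows that $\varrho\,dx/x$ is regular at all
smooth points, including the special ones, and at the nodes which are neither
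free nor special.

At a special node, write $A_a=c_ay_0+A_a'$ with $c_a\in k$, $A_a'\in V_1$ and
$y_0\in V$ fixed. The $A_a'm_a'$ are regular there, hence so is
$y_0\sum c_am_a'$. Thus $\varrho$ has the same residues as
$y_0\sum\partial(c_a)m_a'\in\Delta\cW$, and these cancel. At the remaining
nodes, we differentiate $A_a(p_j)=A_a(p_j')$. This shows that the residues
cancel for $j\neq i$, and add up to $-\Gamma_i$ for $j=i$. The residue theorem
proves the claim.

Now choose a matrix $P$ with entries in $\cW$ and $\Delta P_{ba}=m_bA_a$. If
$\Delta\psi=ym'$ with $y\in V_1$, then $P\psi$ has entries in $\cW$, since the
relation kills the double poles. Also
$$\Delta(P\psi)=y_\psi m+yPm'.$$
By the claim, the entries of $Pm'$ lie in $V_1^\perp$. So after subtracting a
constant matrix, we may assume $Pm'=0$. Then $P$ maps $U(V_1,V_1^\perp)$ to
$U(V'^\perp,V')$. Since $(\Delta P)m'=0$, it kills both $m'$ and
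$\sigma^{-1}m'$, and so has rank less than $s$. If $P\neq0$, then by
\eqref{eq:simple} its kernel and image on $U(V_1,V_1^\perp)$ both have nullity
$0$, which is absurd. Hence $P=0$ and the relation is trivial.
\end{proof}

\section{The structure of the cokernel}\label{sec:coker}

We remain in Situation \ref{sit:nodal}. Let
$\lambda\in H^0(L^{\otimes2})^*=H^1(\omega\otimes L^{-2})$ annihilate the
image of $\mu_L$. It defines an extension
$$0\to\omega\otimes L^{-1}\to E\to L\to0$$
in which all sections of $L$ lift, so $h^0(E)=N:=r+s+1$. Choose lifts, and
write their wedge products as $\Delta\Psi$ with
$\Psi\in\bigwedge^2V^*\otimes\cW$. Then
$$\Delta\Psi=f\wedge\eta$$
for some $\eta\in V^*\otimes K$, which $\lambda$ determines modulo
$V^*\otimes V'+Kf$. We regard $\Psi$ as a skew form on $U\otimes K$. Let
$\vp:U\otimes K\to U_0\otimes K$ be the projection with coordinates $\vp_a$,
and let $F^\circ$ be its kernel.

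\begin{defn}
We say $\lambda$ is \textbf{ordinary} if $\Psi$ agrees on $F^\circ$ with a
constant skew form $C\in\bigwedge^2U^*$.
\end{defn}

In this case $\Psi=C(1-\vp,1-\vp)$. If $C$ vanishes on $U_0$, it follows that
we can change the lifts so that their wedge products vanish. As $V$ generates
$L$, they then split the extension. So $C|_{U_0}\neq0$ if $\lambda\neq0$.

\begin{prop}\label{prop:structure}
If $\lambda$ is not ordinary, there exist
\begin{itemize}
\item a hyperplane $U_1=\ker\xi$ of $U$ not containing $U_0$;
\item a cyclic system $U'$ of rank $s+1$, nullity $r$ and degree at most
$g+\rho$;
\item a surjection $\pi:U'\to U_1$ with kernel $ku_-$, such that
$\pi^*F\subseteq F'$;
\item a constant skew form $C$ and a covector $\psi$ on $U$, and a constant
covector $\ell$ on $U'$ with $\ell(u_-)=1$,
\end{itemize}
such that $\Psi=C+\xi\wedge\psi$ on $F^\circ$, and $\pi^*\psi+\ell\in F'$.
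\end{prop}

\begin{proof}
Let $S$ be the column vector of sections of $E$ given by a basis of $V'$
followed by our lifts. Write $S\wedge S^{\mathrm t}=\Delta\widetilde\Psi$,
where $\widetilde\Psi$ is skew with entries in $\cW$ and has diagonal blocks
$0$ and $\Psi$. Consider the system
$\cU=k^N\oplus\widetilde\Psi k^N\subseteq K^N$, which has rank and nullity
$N$. As in Lemma \ref{lem:bn}, it has no constant covectors in its space $F$,
and $\delta(\cU)\leq2$ and $\deg\cU\leq2g$. Projection to the first $s$
coordinates gives an exact sequence
\begin{equation}\label{eq:ext}
0\to U(V',V)\to\cU\to U\to0.
\end{equation}

\textbf{Step 1:} a nonscalar matrix over $K$ preserves $\cU$. Let $Q$ be a
constant matrix in the kernel of the Petri map
$H^0(E)^{\otimes2}\to H^0(E\otimes E)=H^1(\End E)^*$. Then
$\dot S=\widetilde\Psi QS=(\sigma\widetilde\Psi)QS$ is regular on the main
component. Expand $\widetilde\Psi=R/\zeta+R_0+\cdots$ at $p_i'$, and put
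$\dot S=R_0QS$ on the inserted line, if there is one. At $p_i$ and $p_i'$ we
have $\dot S=R_0QS+RQ\theta S$. Since $R$ is, up to sign, the residue of
$S\wedge S^{\mathrm t}$, the last term is obtained by applying one
endomorphism of the fiber of $E$ to all entries of $S$.

Thus $\dot S$ extends all sections to a first-order deformation of the gluing
of $E$. The class of this deformation in $H^1(\End E)$ therefore annihilates
the image of the Petri map. Hence the $Q$ for which it vanishes form a space
of dimension at least
$$N^2-h^1(\End E)=N^2-4g-O(r)=(r+1-s)^2-O(r).$$
Here $h^0(\End E)\leq2+h^0(L^2\otimes\omega^{-1})=O(r)$.

For such $Q$ we have $\dot S=C_1S+aS$, with $C_1$ a constant matrix and $a$ an
endomorphism of $E$ on the normalization. The matrix
$(\widetilde\Psi Q-C_1)\widetilde\Psi$ has entries in $\cW$, since $RQR=0$.
Its image under $\Delta$ is
$(\Delta\widetilde\Psi)Q\sigma\widetilde\Psi+aS\wedge S^{\mathrm t}$, which
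has the form $S\wedge S'^{\mathrm t}$ for a vector $S'$ of rational sections.
The rational sections $e$ with $H^0(E)\wedge e\subseteq\Delta\cW$ contain
$H^0(E)$ with codimension at most $\dim V'^\perp/V=O(1)$. So after $O(r)$ more
linear conditions on $Q$, the entries of $S'$ lie in $H^0(E)$. Then
$\widetilde\Psi Q-C_1$ preserves $\cU$, and it is nonconstant if $Q\neq0$.

\textbf{Step 2:} a subsystem. Subtracting an e\-igen\-value on $\cU$, we may
assume the matrix of Step 1 is singular. Its kernel and image in $\cU$ have
ranks less than $N$, with sum at most $N$, and nullities with sum at least
$N$. By \eqref{eq:simple} and \eqref{eq:ext}, a subspace of $\cU$ of rank less
than $N$ has nullity at most $r+1$. So both nullities are positive.

Let $U'\subseteq\cU$ be a subspace of positive nullity whose rank is minimal,
enlarged so that $U'=\cU\cap KU'$. Its rank is at most $N/2$. By minimality
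$F'$ contains no nonzero constant covector, and the same holds for $\cU/U'$.
By Lemma \ref{lem:cyclic}, both systems are cyclic. By \eqref{eq:simple} and
\eqref{eq:ext}, the rank and nullity of $U'$ are $s+a$ and $r+1-b$, with
$a,b\geq0$. Put $D=r+1-s$, so that $2a\leq D$. Applying \eqref{eq:plucker} to
$U'$ and $\cU/U'$, whose degrees add up to at most $2g$, we get
\begin{equation}\label{eq:ab}
aD+b(D-2a)\leq2\rho.
\end{equation}
In particular $a,b=O(1)$.

\textbf{Step 3:} duality. Give $\cU=k^N\oplus k^N$ the hyperbolic symmetric
form. As $\widetilde\Psi$ is skew, the kernel $\cN$ of $\cU\otimes K\to K^N$
is maximal isotropic. It follows that the orthogonal complement $U^\dagger$ of
$U'$ has rank $s+b$ and nullity $r+1-a$. Minimality gives $b\geq a$. By
\eqref{eq:simple}, the image of $U^\dagger$ in $\cU/U'$ has nullity $0$, so
$U^\dagger\cap U'$ has nullity $r+1-a$. Hence $a=b$, and $U'=U^\dagger$ by
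minimality. Since $2(D-2)>\rho$, inequality \eqref{eq:ab} now gives $a\leq1$.

The sequence \eqref{eq:ext} has an evident isotropic splitting
$\cU=U^*\oplus U$. With a suitable choice of sign,
$$\cN=\{(\Psi w+\phi,w):w\in F^\circ,\ \phi\in F\}.$$
Any maximal isotropic subspace of $\cU$ has the form
$\{(Cy+c,y):y\in U_1,\ c|_{U_1}=0\}$, with $U_1\subseteq U$ and $C$ skew.
Writing $U'$ in this way and intersecting with $\cN$, we find
$$a=\operatorname{codim}U_1+\rk\bigl((\Psi-C)|_{F^\circ\cap(U_1\otimes K)}
\bigr).$$
The last term is even, hence zero. If $a=0$, then $\lambda$ is ordinary. So
$U_1=\ker\xi$ is a hyperplane. Choose $w\in F^\circ$ with $\xi(w)=1$, and put
$\psi=(\Psi-C)(w,\cdot)$ and $u_-=(\xi,0)$. Then $\Psi-C=\xi\wedge\psi$ on
$F^\circ$, and pairing with $(\Psi w,w)\in\cN$ gives an element
$\pi^*\psi+\ell$ of $F'$. Also $\deg U'\leq2g-r(s+1)\leq g+\rho$.

Finally, suppose that $U_0\subseteq U_1$, and put $V_1=U_1/U_0$. We may
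replace $\psi$ by $\psi\circ(1-\vp)$. Then
$\xi\wedge\psi=\Psi-C(1-\vp,1-\vp)$, so $\psi(V_1)\subseteq\cW$. The covector
$\Delta\pi^*\psi$ lies in $F'+\sigma F'$ and kills $\pi^{-1}U_0$, so it equals
$n\pi^*f$ for some $n\in V_1^\perp$. As $F'$ contains no constant covector,
$n\notin V'$. This contradicts Proposition \ref{prop:petri} (2).
\end{proof}

\begin{notn}\label{notn:generators}
In Proposition \ref{prop:structure}, normalize the generator $v'$ of $U'$ by
$v'(u_-)=1$. Then $\Delta v'$ generates $\pi^*F$, so we can normalize the
generator $v$ of $U$ by $\pi^*v=\Delta v'$.
\end{notn}

By Lemma \ref{lem:plucker} (2), the space $v'(U')$ depends on $O(r)$
parameters. So do $\xi$ and $v(U)$, since $v(U_1)=\Delta v'(U')$ fixes the
normalization of $v$ up to a scalar. We have $\pi^*\psi+\ell\equiv v'$ modulo
$\pi^*F$, so these data determine $\Psi|_{F^\circ}$ modulo constant forms.
Applying this to a generic $\lambda$, we obtain:

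\begin{cor}\label{cor:ordinary}
The ordinary elements form a linear subspace of codimension $O(r)$ in
$(\operatorname{coker}\mu_L)^*$.
\end{cor}

\section{Nondegeneracy calculations}\label{sec:nondegen}

We now introduce the pairing which governs first-order deformations of the
nodes, and compute its leading terms.

\begin{sit}\label{sit:formal}
Let $t\to\infty$ and $2t-1\leq u=O(t)$. Let $H\subseteq k((x))$ be a space of
dimension $N=t+u$, whose orders $o_1<\dots<o_N$ satisfy
\begin{equation}\label{eq:gaps}
\sum_j\max(0,o_{j+1}-o_j-1)\min(j,N-j)=O(t).
\end{equation}
Let $I$ be the space of symmetric tensors
$\kappa=\sum\kappa_{ij}h_i\otimes h_j$ on $H$ satisfying
$\sum\kappa_{ij}h_i\sigma^ch_j=0$ for $0\leq c\leq t$. We consider pairs
$(H_0,\alpha)$, where $H_0\in\Gr(t,H)$ and $\alpha$ is a nonzero skew form on
$H_0$, up to scalar. Viewing $\alpha$ as an element of $\bigwedge^{t-2}H_0$,
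we set
$$T(\kappa,\alpha)=\sum\kappa_{ij}\Cas(\theta h_i,h_j,\alpha).$$

We also allow a \textbf{logarithmic case}. Here
$H\subseteq k((x))+k\log x$, the space $I$ is formed from
$H^\flat=H\cap k((x))$, and we require that $1\in H_0$ and
$\alpha\in\bigwedge^{t-2}H^\flat+1\wedge\bigwedge^{t-3}H$. We give $\log x$
order $0$, and place it just before $1$ in the flag of orders. So one order
may be repeated.
\end{sit}

Only differences of orders will matter. By \eqref{eq:gaps}, we may shift them
so that the set of orders differs from $\{1,\dots,N\}$ in $O(\sqrt t)$
elements. The \textbf{weight} of a tensor is the least total order of its
terms, in a basis adapted to the flag of orders.

\begin{defn}
The \textbf{holes} are the $t$ orders of $H_0$. In an adapted basis of $H_0$,
let $\nu$ be the largest sum of two holes on whose basis vectors $\alpha$ is
nonzero. The pairs of holes which achieve this are the \textbf{leading pairs}.
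\end{defn}

The terms of least weight of $\alpha\in\bigwedge^{t-2}H$ are obtained by
omitting a leading pair from the holes. So the weight of $\alpha$ is the sum
of the holes minus $\nu$. Distinct leading pairs have no order in common. This
remains true in the logarithmic case, where a term containing $\log x$ also
contains $1$. Finally, $\alpha$ is divisible by every element of its kernel,
so the leading pairs avoid the orders of $\ker\alpha$, except possibly the
repeated order.

For a weight $w$, put $X_j=q^j+q^{w-j}$. This is strictly monotone in $j$ on
either side of $w/2$.

\begin{lem}\label{lem:integral}
For each $w$ there are an integer $l_w\geq0$, a measure $\varpi_w$ with
positive density on $(-\infty,-2q^{w/2})$, and a linear map $\kappa\mapsto h$
from the elements of $I$ of weight at least $w$ to the polynomials of degree
less than $l_w$. Its kernel consists of the elements of weight greater than
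$w$. If $T(\kappa,\alpha)=0$, then
\begin{equation}\label{eq:orth}
\int hE\,d\varpi_w=0,\quad\text{where}\quad
E(X)=\sum_{\{a,b\}\text{ leading}}c_{ab}
\prod_{\text{holes }j\neq a,b}(X-X_j),
\end{equation}
and the $c_{ab}\in k^*$ are independent of $w$. We have $l_w=0$ unless
$t-O(\sqrt t)\leq w/2\leq u+O(\sqrt t)$, and in this range
$l_w=\min(w/2-t,u-w/2)+O(\sqrt t)$. In particular,
$$\dim I\leq\sum_wl_w=(u-t)^2/2+o(t^2).$$
\end{lem}

Here the integral is extended $k$-linearly from real polynomials.

\begin{proof}
Let $\sum_{i+j=w}\kappa_{ij}x^i\otimes x^j$ be the weight-$w$ part of
$\kappa$. Suppose there are $P$ orders $i\geq w/2$ such that $w-i$ is also an
order, and let $G=\prod(X-X_i)$ be the product over these. The equations of
$I$ say that $\sum\kappa_{ij}(q^{ci}+q^{cj})=0$ for $c\leq t$. Equivalently,
$\sum\kappa_{ij}R(X_i)=0$ for all polynomials $R$ of degree at most $t$. By
Lagrange interpolation, the total coefficient of $X_i$ is then
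$h(X_i)/G'(X_i)$ for a unique $h$ of degree less than
$l_w:=\max(0,P-t-1)$. The estimates for $l_w$ follow.

For $i+j=w$ we have $(q^a-q^i)(q^a-q^j)=q^a(X_a-X_i)$. We expand the
Vandermonde determinants, which are confluent if the repeated order occurs
twice. The vanishing of the lowest coefficient of $T$ becomes
$$\sum_{i>j}\kappa_{ij}(i-j)(q^i-q^j)E(X_i)=0.$$
Write $X=2q^{w/2}\cosh\zeta$. The function $\zeta\sinh\zeta$ is holomorphic in
$X$ away from $(-\infty,-2q^{w/2}]$, and the sum above is a nonzero multiple
of the sum of the residues of $hE\,\zeta\sinh\zeta\,dX/G$. The integrand is
$O(|X|^{-3}\log|X|)$, so we may move the contour to the cut. There
$\zeta=a\pm\pi\sqrt{-1}$ with $a>0$, and $\zeta\sinh\zeta$ jumps by a constant
times $\sinh a$. So we can take $d\varpi_w=\sinh a\,dX/|G|$.
\end{proof}

We need two independence statements for the equations \eqref{eq:orth}. The
first is approximate, but allows several leading pairs.

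\begin{lem}\label{lem:crude}
Let $S$, $D$ and $J$ be disjoint sets of orders, with the repeated order
counted in $D$. For each $y\in S$, let $E_y$ be a polynomial as in
\eqref{eq:orth}, with coefficients not all zero. Suppose its holes are $J$,
$S\smallsetminus\{y\}$ and a subset of $D$ containing all leading pairs.

Then each $y$ has at most $|D|$ \emph{bad} weights, with the following
property. If $S$ lies on one side of $w/2$, the equations given by the $E_y$
have rank at least
$$\min(l_w,|S|)-|D|-\#\{y:w\text{ is bad for }y\}.$$
\end{lem}

\begin{proof}
Write $E_y=\prod_{j\in J}(X-X_j)\cdot\widetilde E_y$, and
$\widetilde E_y=G_y\prod_{j\in S\smallsetminus\{y\}}(X-X_j)$. Call $w$ bad if
$G_y(X_y)=0$. As a function of $z=q^{w-y}$, the value $G_y(X_y)$ is a
polynomial of degree less than $|D|$. It is nonzero, because the functions
$1/((z-q^a)(z-q^b))$ for disjoint pairs are independent. This bounds the
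number of bad weights.

Evaluating at the distinct points $X_y$, we see that the $\widetilde E_y$ for
which $w$ is not bad are independent. They lie in the space of polynomials of
degree at most $t-2-|J|$, which has dimension between $|S|$ and $|S|+|D|$.
The pairing of this space with the polynomials $h$ has maximal rank, since
$\prod_{j\in J}(X-X_j)$ has constant sign on the support of $\varpi_w$.
\end{proof}

\begin{lem}\label{lem:exact}
Let $\Pi$ be a real polynomial of degree $t-1+M$ with positive roots, where
$M\geq1$. Let $S_1,S_2,\dots$ be finite sets of positive numbers with disjoint
convex hulls, and let $\Pi_j$ be a factor of $\Pi$ of degree $t-1$ vanishing
on $S_j$. Suppose that $\sum_j(|S_j|-M)\geq l_w$. If $\deg h<l_w$ and
$$\int\frac{h\,\Pi_j}{X-y}\,d\varpi_w=0
\quad\text{for all $j$ and all }y\in S_j,$$
then $h=0$.
\end{lem}

\begin{proof}
The equations are real, so we may assume $h$ is real. For distinct
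$y_0,\dots,y_M$ in $S_j$, partial fractions express $\Pi/\prod(X-y_i)$ as a
combination of the $\Pi_j/(X-y_i)$, so it is orthogonal to $h$. This says that
an $M$-fold antiderivative of
$$\phi(y)=\int h\,\Pi\,(y-X)^{-M-1}d\varpi_w$$
has vanishing $M$th divided differences on $S_j$. By Rolle's theorem, $\phi$
has at least $|S_j|-M$ zeroes in the convex hull of $S_j$, and so at least
$l_w$ positive zeroes. On the other hand,
$M!\,(y-X)^{-M-1}=\int_0^\infty\tau^Me^{-\tau y}e^{\tau X}d\tau$. The Laplace
transform of a nonzero function has at most as many real zeroes as the
function has sign changes (Descartes' rule; see \cite{ka}). Applying this
twice, we find that $\phi$ has at most $\deg h$ positive zeroes if $h\neq0$.
\end{proof}

\section{A bound on the kernel}\label{sec:crit}

The goal of this section is the following result.

\begin{thm}\label{thm:kernel}
In Situation \ref{sit:formal}, let $Y$ be an irreducible closed variety of
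pairs $(H_0,\alpha)$. Suppose that its image in $\Gr(t,H)$ has codimension
$O(t)$, with general fiber of dimension $n$, and that $n=0$ in the logarithmic
case. Let $Z$ be the kernel of $T(\cdot,\alpha)$ on $I$ at the generic point
of $Y$. Then we cannot have, along the whole sequence,
\begin{equation}\label{eq:big}
Z\neq0\quad\text{and}\quad\dim Z\geq(u-t)^2/2-n-o(t^2).
\end{equation}
\end{thm}

We will construct descending chains of irreducible subvarieties of $Y$. Their
geometric generic points are called \textbf{stages}, and we choose a place
specializing each stage to the next. Usually we only specify the image $B$ in
the Grassmannian, and take a component of its preimage which dominates it. The
fiber dimension then does not decrease. Each stage gives an equation
\eqref{eq:orth}, whose coefficients $(c_{ab})$ we specialize projectively to
the last stage.

\begin{lem}\label{lem:accumulate}
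Assign increasing weights $w$ to successive disjoint runs of stages. Let
$\rk_w$ be the rank of the equations \eqref{eq:orth} from the run of weight
$w$, or $0$ if there is no such run. Then $\dim Z\leq\sum_w(l_w-\rk_w)$.
\end{lem}

\begin{proof}
Specialization preserves the dimension of a subspace of $I$, lower bounds for
its weights, and the equation $T=0$. Suppose we reach the run of weight $w$
with a subspace whose elements have weight at least $w$. At the end of the
run, its image under $\kappa\mapsto h$ satisfies all the equations of the run,
so has dimension at most $l_w-\rk_w$. Pass to the kernel, and continue.
\end{proof}

We allow $B$ to lie in the Grassmannian of a subquotient $H'$ of $H$, with
$H_0$ the preimage. The orders of $H'$ are its \textbf{positions}. A position
is \textbf{occupied} if it is an order of the general member of $B$, and
\textbf{vacant} otherwise. A \textbf{box} is a vacant position together with a
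higher occupied one. The number of boxes is the codimension of the Schubert
cell containing the generic point of $B$. Let $c(B)$ be the codimension of $B$
in the closure of that cell.

\begin{defn}
A \textbf{sweep} is the following procedure. Suppose the lowest vacant
position, which we call the \textbf{gap}, is the $\gamma$th. Up to scalar,
there is a unique linear form $\ell$ on $H'$ killing both the general member
of $B$ and all elements of order higher than the gap. This gives a rational
map $B\dashrightarrow\PP^{\gamma-1}$.

If the map is nonconstant, the closure of its image meets the hyperplane of
forms which kill all elements of order at least the gap. Take a component of
the preimage of this hyperplane in the closure of the graph, and replace $B$
by its image. This is a \textbf{step}, and we repeat. Once the map is
constant, we replace $H'$ by $\ker\ell$ and stop. The final value of
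$\gamma-1$ is the \textbf{deficit} of the sweep.

A \textbf{raise} is the dual procedure. It moves the highest occupied position
upward until the corresponding line in $H'$ is constant, and then divides $H'$
by this line. Its deficit is the number of positions left above.
\end{defn}

If a step adds $\beta$ boxes, we call $\beta-1$ its \textbf{surplus}. A step
of surplus $0$ is \textbf{simple}. A simple step of a sweep moves the hole
just below the gap into the gap.

\begin{lem}\label{lem:sweep}
In any sequence of sweeps and raises starting from $B$, the total surplus is
at most $2c(B)$, and the total deficit is at most $c(B)$.
\end{lem}

\begin{proof}
By duality it suffices to consider sweeps. Suppose that after a step there are
$e+1$ vacant positions below the old gap. The forms $\ell$ over a general
point of the new $B$ lie in a $\PP^e$, so $\dim B$ has dropped by at most
$e+1$. At least $(e+1)^2$ boxes were added, so $e\leq(\beta-1)/2$. Hence
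$c(B)$ drops by at least $(\beta-1)/2$. When we pass to $\ker\ell$, the
dimension of the cell drops by the deficit, and $B$ is unchanged.
\end{proof}

\begin{rem}\label{rem:shape}
Every step adds a box involving the position which is eventually deleted. So
only surplus boxes survive a sweep or a raise. Suppose we start in codimension
$O(t)$, and perform $z$ sweeps and $t-m$ raises. There are then $O(t)$ boxes,
and all but $O(\sqrt t)$ deficits are at most $\sqrt t$. Hence the occupied
positions differ from $\{z+1,\dots,z+m\}$ in $O(\sqrt t)$ elements. Moreover,
all but $o(t)$ sweeps have $m-o(t)$ steps, since any missing step is accounted
for by a deficit, a surplus or an initial box. The same statements hold for
the lowest $m$ holes when further holes lie far above them, as in Lemma
\ref{lem:lift} below.
\end{rem}

Number the holes $1,\dots,t$ in increasing order. The \textbf{indices} of a
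subspace $R\subseteq H_0$ are the numbers of those holes which are orders of
$R$. The \textbf{excess} of a step is the increase in the sum of the holes,
minus $1$.

\begin{lem}\label{lem:drift}
Consider sweeps in which $H'$ is a subspace of $H$, and $c(B)=O(t)$.
\begin{enumerate}
\item If $R\subseteq H_0$ is specialized along with $H_0$, no index of $R$
decreases in a simple step. In a step adding $\beta$ boxes, the decreases add
up to at most $\beta$.
\item Over $O(t)$ consecutive sweeps, the oscillations of $\nu$ within the
individual sweeps add up to $O(t)$.
\end{enumerate}
Part (1) also holds for subspaces of the image of $H_0$ in any subquotient
$H'$.
\end{lem}

\begin{proof}
In a simple step, the flag of orders on $H_0$ specializes to the new flag of
orders, which gives the first assertion. In general, the orders of $R$ do not
decrease. The number of holes up to a given position may drop, but these drops
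add up to $\beta$ over all positions. This proves (1).

A step has positive excess only through its surplus, or because a hole crosses
a deleted position or an integer which is not an order. By Lemma
\ref{lem:sweep} and \eqref{eq:gaps}, the total excess is $O(t)$. The weight of
$\alpha$ cannot decrease under specialization, so in one step $\nu$ rises by
at most $1$ plus the excess. In a stretch of steps of excess $0$ within one
sweep, the flag specializes and each hole moves at most once, so $\nu$ rises
by at most $2$. Thus any rise of $\nu$ within a sweep of total excess $e$ is
$O(1+e)$. Since $\nu=O(t)$, part (2) follows.
\end{proof}

To use Lemma \ref{lem:crude} we need few leading pairs, and for this we move
blocks of holes far above the others. Fix a small $\ve>0$. Until the end of
Proposition \ref{prop:coarse}, the constants in terms such as $O(t)$ may
depend on $\ve$, while those in terms such as $O(\sqrt\ve)$ do not. Put
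$$b=\lfloor\ve t\rfloor,\qquad h_i=N-b-i(b+\lfloor\ve^2t\rfloor).$$
Let $H^i\subseteq H$ be the step of the flag of orders with codimension $h_i$.
For a subspace $H'\subseteq H$, let $\Omega_j\subseteq\Gr(t,H')$ be the
Schubert variety defined by $\dim H_0\cap H^i\geq ib$ for $i\leq j$.

\begin{lem}\label{lem:lift}
Suppose that $H'\supseteq H^{j+1}$ has codimension at most $u-t$, and that
$m=t-jb\geq2b$. Then any subvariety $B$ of codimension $O(t)$ in $\Omega_j$
contains a subvariety of codimension $O(t)$ in $\Omega_{j+1}$.
\end{lem}

\begin{proof}
Let $\widetilde\Omega_j$ be the variety of flags
$A_1\subset\dots\subset A_j\subset H_0$ with $A_i\subseteq H^i$ and
$\dim A_i=ib$. It is a tower of Grassmann bundles, birational to $\Omega_j$.
Lift $B$ to $\widetilde B\subseteq\widetilde\Omega_j$.

A nonempty fiber of $\widetilde B$ over $(A_1,\dots,A_j)$ has codimension
$O(t)$ in $\Gr(m,H'/A_j)$. Its class is therefore a nonnegative combination of
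Schubert classes whose $(m-b+1)$st parts are $O(1)$. Consider the condition of
meeting $H^{j+1}/A_j$ in dimension $b$. It corresponds to a rectangle with $b$
rows, each falling short of the full width by at least $b$. So the product of
the two classes is nonzero, and the preimage of $\widetilde B$ in
$\widetilde\Omega_{j+1}$ is nonempty. Its components have codimension $O(t)$,
since both ambient varieties are smooth.

In $\widetilde\Omega_{j+1}$, the condition that $A_{i+1}/A_i$ meet $H^i/A_i$
in dimension $e$ has codimension at least $e\lfloor\ve^2t\rfloor$. The same
holds for $H_0/A_{j+1}$ and $H^{j+1}/A_{j+1}$. Hence
$\dim H_0\cap H^i=ib+O(1)$ at the generic point of our component, and its
fibers over $\Omega_{j+1}$ have dimension $O(t)$.
\end{proof}

\begin{prop}\label{prop:coarse}
If \eqref{eq:big} holds, then $n=t^2/2-o(t^2)$ and $u=2t+o(t)$.
\end{prop}

\begin{proof}
We may assume that $2n/t^2\to a^2$ and $u/t\to\upsilon$, with $0\leq a\leq1$
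and $\upsilon\geq2$. By Lemma \ref{lem:accumulate}, every choice of runs
satisfies
\begin{equation}\label{eq:budget}
\sum_w\rk_w\leq(a^2/2+o(1))t^2.
\end{equation}

\textbf{The procedure.} We perform $u-t-4b$ sweeps. Write $z$ for the number
completed so far. Throughout, $B$ has codimension $O(t)$ in $\Omega_j$ between
sweeps, where initially $j=0$, and we put $m=t-jb$. If at some stage both
members of a leading pair are at most $z+m$, we finish the sweep and then
increase $j$ by Lemma \ref{lem:lift}. This happens at most $O(1)$ times. We
stop early if $m<\ve^{1/3}t$.

Consider a stage which triggers an increase, with $j\geq1$. Then
$\nu\leq2(z+m)<h_j+z-O(\sqrt t)$. So $\alpha$ pairs $H_0\cap H^j$ trivially
with all elements of $H_0$ of order at least $z$. These have codimension
$O(\sqrt t)$ in $H_0$, so $R=\ker\alpha\cap H^j$ has codimension $O(\sqrt t)$
in $H_0\cap H^j$. The forms with such a kernel make up a variety of dimension
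at most $m^2/2+o(t^2)$, whence $m\geq(a-o(1))t$. We specialize $R$ along until
the next increase; if $j=0$, we take $R=0$. It follows that, until we stop,
$$m\geq m_0:=\max(a-2\ve,\ve^{1/3})\,t.$$

Let $D$ be the set of orders which, at some time in a given sweep, belong to a
leading pair or are occupied or vacated in a nonsimple step. Include also the
repeated order. We claim that $|D|\leq2b+o(t)$ for all but $o(t)$ sweeps.

The sum of the indices of $R$ starts within $O(t^{3/2})$ of its largest
possible value. By Lemma \ref{lem:drift} (1), the total movement of these
indices is therefore $O(t^{3/2})$. Using also Lemmas \ref{lem:sweep} and
\ref{lem:drift} (2), we see that all but $o(t)$ sweeps have these properties:
no increase is triggered, the surplus and the oscillation of $\nu$ are at most
$t^{1/5}$, and the indices of $R$ move by at most $t^{7/10}$ in total. In such
a sweep, every leading pair contains a hole greater than $z+m$ which is not an
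order of $R$. Throughout the sweep, such holes lie in $[h_j,h_j+b]$ or in a
set of $O(t^{7/10})$ further orders. The other member of the pair is
determined by $\nu$. This proves the claim.

Fix a shift $0\leq\varsigma\leq\sqrt\ve\,t$. Give the two halves of the $z$th
sweep the weights $2(t+z)+\varsigma$ and $2(t+z)+\varsigma+1$. By Remark
\ref{rem:shape}, apart from $o(t)$ sweeps, each half has at least
$m_0/2-o(t)$ gaps lying below $w/2$. Lemma \ref{lem:crude} applies, with $S$
the set of these gaps outside $D$. Each stage has $O(\ve)t$ bad weights. So
for some $\varsigma$, only $O(\sqrt\ve)t^2$ stages are assigned a bad weight.
For this shift,
\begin{equation}\label{eq:gain}
\sum_w\rk_w\geq\sum_w\min(l_w,m_0/2)-O(\sqrt\ve)t^2
=m_0(u-t)-m_0^2/2-O(\sqrt\ve)t^2,
\end{equation}
provided that we did not stop early.

\textbf{Case $a>0$.} For small $\ve$ we do not stop early. Comparing
\eqref{eq:gain} with \eqref{eq:budget} and letting $\ve\to0$, we get
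$a(\upsilon-1)\leq a^2$. Thus $a=1$ and $\upsilon=2$, as desired.

\textbf{Case $a=0$.} For small $\ve$, \eqref{eq:gain} contradicts
\eqref{eq:budget}, so we must have stopped early. We now sweep the upper holes
instead. Write the general $H_0$ as $W\oplus(H_0\cap H^j)$, and fix a general
such $W$. The map $(W,A)\mapsto W\oplus A$ onto the Schubert cell is smooth.
So we obtain a subvariety $B$ of a Grassmannian of $H^j$ with $c(B)=O(t)$.

Its holes form $j$ blocks, up to $O(t)$ boxes. The first $j\lfloor\ve^2
t\rfloor$ sweeps delete the vacant positions between the blocks. We then
perform $\lfloor b/2\rfloor$ more sweeps, of which all but $o(t)$ have
$t-m-o(t)$ steps. The leading pairs avoid the orders of $R$, and
$\dim R\geq t-m-b-o(t)$. So as before, $|D|=O(\ve^{1/3})t$ for all but $o(t)$
of these sweeps.

Give them consecutive weights starting from $3t+\varsigma$, where
$0\leq\varsigma\leq\ve^{1/6}t$. Then $l_w\geq t/3$, and the gaps lie above
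$w/2$. Applying Lemma \ref{lem:crude} and averaging over $\varsigma$, we get
$$\sum_w\rk_w\geq\frac\ve2\left(\frac13-O(\ve^{1/6})\right)t^2,$$
which contradicts \eqref{eq:budget}.
\end{proof}

In the remaining case, $\alpha$ moves in so large a family that we can arrange
to have a single leading pair, and use the exact Lemma \ref{lem:exact}.

\begin{proof}[Proof of Theorem \ref{thm:kernel}]
Assume \eqref{eq:big}. By Proposition \ref{prop:coarse}, we have $u=2t+o(t)$,
and the fibers of $Y$ have codimension $o(t^2)$ in
$\PP(\bigwedge^2H_0^*)$. We start again from $Y$, and show that $Z=0$.

We begin with a raise, and then perform at most $t$ sweeps, with further
raises in between. Let $e$ be the vector fixed by the latest raise, and let
$A$ be the span of those fixed by earlier ones. We will always have
$A\subseteq\ker\alpha$, so we work in $H/A$. Let $c'$ be the codimension of
the fiber in $\PP(\bigwedge^2(H_0/A)^*)$. The \emph{partner} is the highest
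hole of $H_0/(A+ke)$ on which $\alpha(e,\cdot)$ is nonzero. After $z$ sweeps,
a stage is \emph{defective} if one of the following holds:
\begin{enumerate}
\item $e$ has order less than $2.9t$;
\item some occupied position exceeds $z+1.1t$;
\item the partner does not exist, or is less than $z+0.9t$.
\end{enumerate}
At any other stage, the order of $e$ and the partner form the unique leading
pair, because $z+3.8t>2z+2.2t$.

At a defective stage, we cut the fibers by the linear conditions
$\alpha(e,\cdot)=0$, finish the sweep, and perform a new raise. If $i$ holes
lay above the partner, then $i$ of these conditions were already satisfied,
so $c'$ drops by at least $i$. As long as there have been fewer than $t/100$
raises, the fibers stay nonempty, and we can count as follows. Case (3) lowers
$c'$ by at least $t/20$, so it occurs $o(t)$ times. Case (1) requires a
deficit of at least $t/20$, and in case (2) the next raise removes at least
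$t/20$ surviving boxes. So these occur $O(1)$ times. Hence there are only
$o(t)$ raises in all.

By the same count and Lemma \ref{lem:drift} (1), the index of the partner
changes $o(t^2)$ times in total. Fix a large constant $M_0$. We \emph{accept}
a sweep if it has no defective stage, has surplus at most $M_0$, has $t-o(t)$
steps, and changes the index of the partner $o(t)$ times. With suitable
choices, at most $t/100$ sweeps are not accepted.

Cut an accepted sweep at each step which is not simple, changes the index of
the partner, or moves the partner. This gives $o(t)$ pieces. Within one piece,
the polynomials $E$ of \eqref{eq:orth} are $\Pi_j/(X-X_y)$, where $\Pi_j$ is
fixed and $y$ is the gap. All the $\Pi_j$ divide $\Pi=\prod(X-X_i)$, the
product over the orders which are holes or gaps during the sweep. It has
degree $t+O(1)$. By Lemma \ref{lem:exact}, a run of $l_w+o(t)$ stages of an
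accepted sweep, with gaps below $w/2$, therefore has $\rk_w=l_w$.

It remains to find such a run for every $w$ with $l_w>0$, in increasing order.
These weights go from $2t-o(t)$ to $4t+o(t)$. In each accepted sweep we treat
three weights while $l_w\leq0.3t$, two while $0.3t<l_w\leq0.45t$, and one
otherwise. This uses at most $0.9t+o(t)$ stages per sweep, and $0.9t+o(t)$
accepted sweeps.

Consider the quantity $w/2-t-z$, which starts at $o(t)$, and ignore for the
moment the sweeps which are not accepted. It rises by $0.1t$ while we first
treat three weights at a time. It is constant while we treat two, and it falls
by $0.1t$ while we treat one. So in fact we always have
$w/2\geq z+0.99t-o(t)$. By Remark \ref{rem:shape}, each accepted sweep has at
least $0.98t$ gaps below $w/2$, which is enough. Lemma \ref{lem:accumulate}
now gives $Z=0$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

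Since $\Sigma^r_d(X)$ is determinantal, its components have dimension at least
$\rho-1-|\chi|$. We must rule out an \textbf{excess component}, meaning one of
larger dimension. We first specialize such a component to the curves of
\S\ref{sec:nodal}, keeping the assumption $r/4<s\leq r/2$.

Let $\cG\subseteq\cP$ be the locus where $h^0(L)\geq r+1$, and let
$\mathcal B_q\subseteq\mathcal B$ be defined by $p_i'=qp_i$. Shrink
$\mathcal B$ around the generic point of $\mathcal B_q$. By Lemma \ref{lem:bn}
and Proposition \ref{prop:petri} (1), we may assume that $h^0(L)=r+1$ on
$\cG$, and that $\cG\to\mathcal B$ is smooth and proper of relative dimension
$\rho$. The maps $\mu_L$ form a map $\mu$ of vector bundles on $\cG$.

\begin{notn}
For $Q\in\ker\mu_L$ and $\lambda\in(\operatorname{coker}\mu_L)^*$, let
$D(Q,\lambda)$ be the cotangent vector $\lambda(d\mu(Q))$ on $\cG$. Let
$Z(\lambda)$ be the space of $Q\in\ker\mu_L$ such that $D(Q,\lambda)$ kills
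all tangent vectors which keep $p_1,\dots,p_g$ fixed.
\end{notn}

\begin{prop}\label{prop:specialize}
If there is an excess component for general $X$, then there are $(X_0,L)$ as
in Situation \ref{sit:nodal} and $\lambda\neq0$ such that
\begin{equation}\label{eq:zlambda}
Z(\lambda)\neq0\quad\text{and}\quad\dim Z(\lambda)\geq(r-s)^2/2-n-O(r).
\end{equation}
Here $n$ is the transcendence degree of $[\lambda]$ over the field of
definition of $(X_0,L)$.
\end{prop}

\begin{proof}
Degenerate $X$ to a general rational $g$-nodal curve, and take the closure of
the component in the compactified Jacobian. Each limit is realized by a line
bundle on a quasistable model, and failure of maximal rank specializes. So
there is an irreducible $\Sigma\subseteq\cG$ of codimension at most $|\chi|$,
dominating $\mathcal B$, along which $\mu$ does not have maximal rank.

At a general point of $\Sigma$, all the $D(Q,\lambda)$ are conormal to
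$\Sigma$. The kernel and cokernel of $\mu$ are nonzero there, and one of them
has dimension greater than $|\chi|$. Hence $D(Q,\lambda)=0$ for some nonzero
$Q$ and $\lambda$. Take such a pair over the generic point of $\Sigma$, after
a finite extension.

We specialize these data along a discrete valuation extending that of the
exceptional divisor of the blowup of $\mathcal B_q$. The limit is a point
$(X_0,L)$ as in Situation \ref{sit:nodal}, with a functional $\lambda\neq0$
such that $Z(\lambda)\neq0$. We also obtain a normal direction
$[\zeta]\in\PP^{g-1}$, generic over $\CC(p)$.

Choose \'etale coordinates $p_i$, $p_i'-qp_i$ and $y_1,\dots,y_\rho$ on $\cG$.
Over the completed valuation ring, consider a second arc in $\cG$, with the
same $p$ and $y$ but with $p'=qp$. Let $I_\infty\subseteq\ker\mu_L$ be the
limit of the kernel of $\mu$ along this arc. By Lemmas \ref{lem:plucker} and
\ref{lem:quadrics}, it has dimension at least $(r-s)^2/2-O(r)$. Given
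$Q\in I_\infty$, extend it to the kernel along the second arc, and pair with
the cokernel functional of the first. Comparing the two arcs to first order
gives
\begin{equation}\label{eq:first-order}
\sum_i\zeta_i\,D(Q,\lambda)(\partial/\partial p_i')=0
\quad\text{for all }Q\in I_\infty.
\end{equation}

Now $(X_0,L,I_\infty)$ is a specialization of a point of
$\cG|_{\mathcal B_q}$ together with its kernel. So it is defined over a field
of transcendence degree at most $g+\rho$ over $\CC$. The linear system
\eqref{eq:first-order} in $\zeta$ is thus defined over a field of
transcendence degree at most $\rho+n$ over $\CC(p)$. As $[\zeta]$ is generic,
the system has rank at most $\rho+n$. The directions $y_j$ impose at most
$\rho$ more conditions on $Q$, and \eqref{eq:zlambda} follows.
\end{proof}

\begin{lem}\label{lem:derivative}
In Situation \ref{sit:nodal}, let $Q\in Z(\lambda)$, and let $\eta$ be as in
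\S\ref{sec:coker}. There is a unique
$\tau\in Q(\eta,\cdot)+V\otimes V'\subseteq V\otimes K$ with $\tau(f)=0$.
Moreover, $\tau(\theta f)$ is regular at each $p_i'$.
\end{lem}

\begin{proof}
Uniqueness is Proposition \ref{prop:petri} (1). The statement does not depend
on the choice of $\eta$, since $Q(f,f)=Q(f,\theta f)=0$. Represent $\lambda$
by principal parts $\hat\lambda$ at smooth points. We may take for $\eta$ a
meromorphic section of $V^*\otimes\omega\otimes L^{-1}$ on $X_0$ with
principal parts $\hat\lambda f$.

Consider the first-order deformations which rescale the gluing of $L$ at the
nodes and move the $p_i'$. A deformation of $f$ is a section $\dot f$ on the
normalization, with jump $J=af+a'\theta f(p_i')$ at each node. Here $a$ and
$a'$ are the deformation parameters, and $a'$ is present only at the nodes
containing a $p_i'$. By Serre duality, $\dot f$ exists if and only if
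$\sum\langle\Res A,J\rangle=0$ for all $A\in V\otimes V'$, the sum being over
the nodes. In that case $D(Q,\lambda)$ takes the value
$2\lambda(Q(f,\dot f))$. By the residue theorem this is
$-2\sum\langle\Res Q(\eta,\cdot),J\rangle$.

So there is a $\tau$ of the stated form with
$\sum\langle\Res\tau,J\rangle=0$ for all values of the parameters. Then
$\tau(f)$ is a section of $\omega$ with no residues, hence zero, and
$\tau(\theta f)$ has no pole at $p_i'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\textbf{Case $r/4<s\leq r/2$.} Suppose there is a sequence of counterexamples
with $r\to\infty$, and take $(X_0,L,\lambda)$ from Proposition
\ref{prop:specialize}. The dimension of $Z(\lambda)$ can only go up when
$\lambda$ specializes. By Corollary \ref{cor:ordinary}, we may therefore
assume either that $\lambda$ is ordinary, or that $n=O(r)$. Indeed, if $n$ is
at least the codimension of the ordinary subspace, we intersect the closure of
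$[\lambda]$ with that subspace, and this lowers $n$ by $O(r)$.

If $\lambda$ is ordinary, put $U'=U$, $\pi=1$ and $\Psi'=C(\vp,\vp)$.
Otherwise, use the notation of Proposition \ref{prop:structure}, replace
$\psi$ by $\psi\circ(1-\vp)$, and put
$$\Psi'=\pi^*C(\vp,\vp)-\pi^*(\xi\circ\vp)\wedge(\pi^*\psi+\ell).$$
In both cases, $\Psi'$ is a nonzero element of $\bigwedge^2F'$. It differs
from $\pi^*\Psi$ by a constant form and a sum of wedge products of the
$\pi^*\vp_a$ with constant covectors. So $\Psi'$ has entries in $\cW$, and
$$\Delta\Psi'=\pi^*f\wedge\eta',\quad\text{with}\quad
\eta'\in\pi^*\eta+U'^*\otimes V'.$$
This is nonzero, as $F'$ contains no constant covector. Hence
$\eta'\in F'+\sigma F'$.

Let $\kappa\in I(U')$ be an element whose image $Q\in\Sym^2V$ lies in
$Z(\lambda)$. As $\kappa$ vanishes on $F'+\sigma F'$, the rule
$\gamma(y\wedge y')=\kappa(\theta y,y')$ defines a $K$-linear form on
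$\bigwedge^2(F'+\sigma F')$. Since $\kappa(\eta',\pi^*f)=0$, the element
$\tau$ of Lemma \ref{lem:derivative} is the image of $\kappa(\eta',\cdot)$,
and
$$\tau(\theta f)=\gamma(\Delta\Psi')=\Delta\gamma(\Psi').$$
Using local frames of the bundle $F'$, we see that $\gamma(\Psi')$ vanishes at
$0$ and has poles at most at the $p_i'$. By the lemma, it has no poles there
either. Therefore
\begin{equation}\label{eq:gauss}
\gamma(\Psi')=0.
\end{equation}

We now pass to Situation \ref{sit:formal}. If $\lambda$ is ordinary, put
$t=s$, $H=v(U)$, $H_0=v(U_0)$ and $\alpha=C|_{U_0}$. Otherwise, using Notation
\ref{notn:generators}, put $t=s+1$ and
$$H=\{h\in k((x))+k\log x:\Delta h\in v(U)\},\qquad
H_0=\{h\in H:\Delta h\in v(U_0)\}.$$
Here $v'(U')$ is a hyperplane in $H$, and the covectors in $F'$ extend to $H$
by $\sigma^jv'\mapsto\sigma^j$. The restriction $\alpha$ of $\Psi'$ to $H_0$
is constant: the $\pi^*\vp_a$ are constant on $H_0$, and $\pi^*\psi+\ell$ is
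constant on the hyperplane $H_0\cap v'(U')$, where $\xi\circ\vp$ vanishes.
Moreover $\alpha(1,\cdot)$ vanishes on that hyperplane, as the logarithmic
case requires.

In both cases \eqref{eq:gaps} follows from \eqref{eq:plucker}. By Laplace
expansion, $T(\kappa,\alpha)$ is a constant multiple of
$\Cas(H_0)\gamma(\Psi')$, so it vanishes by \eqref{eq:gauss}. If $\lambda$ is
ordinary, Lemma \ref{lem:quadrics} shows that the $\kappa$ under consideration
form a space isomorphic to $Z(\lambda)$. If not, then $n=O(r)$, so
$Z(\lambda)$ has codimension $o(r^2)$ in $I(U)$ by Lemma \ref{lem:integral}.
By Lemma \ref{lem:plucker} (1), our $\kappa$ then form a space of dimension at
least $(r-s)^2/2-o(r^2)$.

The space $H$ is defined over an algebraically closed field $k_0$ of
transcendence degree $O(r)$ over $\CC$. Recall that $(U,U_0)$ determines all
but $\rho$ of the $p_i$, and that $L$ moves in at most $\rho$ parameters. So
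after enlarging $k_0$ by $O(r)$ elements, $(X_0,L)$ is algebraic over
$k_0(H_0)$. Let $Y$ be the closure of $(H_0,\alpha)$ over $k_0$. Its image in
$\Gr(t,H)$ has dimension at least $g-O(r)$, hence codimension $O(r)$.

In the ordinary case, $\alpha$ can be chosen to depend linearly and
injectively on $\lambda$, so the fibers of $Y$ have dimension at least
$n-O(r)$. In the other case, we cut the fibers down to dimension $0$ by
hyperplanes. Either way \eqref{eq:big} holds, contradicting Theorem
\ref{thm:kernel}.

\textbf{Case $s\leq r/4$.} We show that every $\mu_L$ is surjective on a
general curve $X$, for large $r$. Otherwise, as in \S\ref{sec:coker}, there is
a nonsplit extension $E$ of $L$ by $\omega_X\otimes L^{-1}$ with
$h^0(E)=r+s+1$.

Teixidor i Bigas \cite{te2} proved that on a general curve, the map
$\Sym^2H^0(E)\to H^0(\Sym^2E)$ is injective for every semistable $E$ of rank
$2$ and canonical determinant. So if $E$ is semistable, then
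$\binom{r+s+2}{2}\leq3g$. This fails for large $r$, since
$(r+s)^2/2-3rs\geq r^2/32$.

If $E$ is unstable, it has a line subbundle $L(-D)$ of degree at least $g$,
with $D>0$. Write $h^0(L(-D))=r+1-b$ and $h^1(L(-D))=s+a$. Then
$a+b=\deg D\leq r-s$, and counting sections of $E$ gives $a\geq b$. The
Brill--Noether theorem gives $a(r+1-b)-bs\leq\rho$. If $a\geq2$, the left side
is at least $2(r-s-1)>\rho$, and if $b=0$, it is at least $r+1$. So $a=b=1$,
and $L$ is not very ample. But on a general curve, such series move in
dimension at most $\rho-r+2<0$, by Theorem 0.5 of \cite{fa}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:normal}]
By Theorem \ref{thm:main}, every $\mu_L$ is surjective, and $L$ is very ample
as just recalled. Green's $H^0$ lemma (Theorem 4.e.1 of \cite{gr}) says that
for $L$ base-point free, $H^0(L)\otimes H^0(M)\to H^0(L\otimes M)$ is
surjective when $h^1(M\otimes L^{-1})\leq h^0(L)-2$. As $s\leq r-1$, this
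applies to $M=L^{\otimes j}$ for all $j\geq2$. Finally, if $s\leq r/2-2$, then
$\chi\geq2(r-1)-\rho>\rho$.
\end{proof}

\end{document}
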